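\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fav}{Fav}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Sharp Hausdorff measure of projections and of Besicovitch sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the sharp form of Marstrand's projection theorem for Hausdorff measures. For regular gauges $f,g$, every planar Borel set of positive $\cH^f$ measure has almost all projections of positive $\cH^g$ measure if and only if $\int_0^1 g^{-1}(\eps f(r))\,r^{-2}\,dr<\infty$ for some $\eps>0$. We use this to determine the exact Hausdorff dimension of the class of planar Besicovitch sets, left open by Keich in 1999: under the usual monotonicity conditions on $h$, they all have positive $\cH^h$ measure if and only if $\int_0^1 r/h(r)\,dr<\infty$. For projections from $\R^n$ to $m$-planes and every $0<s\le m$, we find the exact power of the logarithm that a set of positive $\cH^s$ measure can lose. It is a piecewise linear function of $s$, with $m-1$ plateaus.
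\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The minimal projection problem}

How small can the typical projection of a set of a given size be? For Hausdorff dimension, the answer is the theorem of J.~Marstrand \cite{Mar} and P.~Mattila \cite{Mat75}: a Borel set $E\subset\R^n$ of dimension $s\le m$ projects onto a set of dimension $s$ in almost every $m$-plane. Hausdorff \emph{measure} need not survive. For instance, a purely unrectifiable planar set of finite length has almost all projections of length zero.

One way to quantify the loss is through the Favard length $\Fav(E(r))$, the average length of the projections of the $r$-neighborhood of a planar set $E$. Mattila \cite{Mat90} showed that $\Fav(E(r))\gtrsim 1/\log(1/r)$ when $\cH^1(E)>0$. Recently A.~Chang, P.~Shmerkin and V.~Suomala \cite{CSS} proved that many random Cantor sets attain this bound almost surely, and Chang, D.~D\k{a}browski and G.~Del Nin \cite{CDD} showed that Mattila's underlying capacity estimate is sharp for every rate of decay. These results concern covers of the projections by intervals of a single length.

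In this paper we solve the corresponding problem for covers by sets of arbitrary sizes, which is the setting of Marstrand's theorem itself. Say that two gauges $(f,g)$ form a \emph{Marstrand pair} for $(n,m)$ if every Borel set $E\subset\R^n$ satisfies
\[
\cH^f(E)>0\quad\Longrightarrow\quad \cH^g(\proj_V E)>0\ \text{ for almost every $m$-plane }V.
\]
The problem is to identify these pairs. The closest earlier results that we know of are the following, all in the plane.

\begin{itemize}
\item Y.~Peres and B.~Solomyak \cite{PS} settled the case $g(r)=r$. If $f(r)/r^2$ is non-increasing, the pair is Marstrand exactly when $\int_0^1 f(r)r^{-2}\,dr<\infty$. Their examples are random, and follow a deterministic example of H.~Joyce and P.~M\"orters \cite{JM}.
\item V.~Beresnevich, K.~Falconer, S.~Velani and A.~Zafeiropoulos \cite{BFVZ} studied general gauges of dimension less than one. For $f(r)=r^s$ and $g(r)=r^s\log^b(1/r)$ with $s<1$, their theorem gives a Marstrand pair when $b>1$. An appendix by D.~Simmons, H.~Yu and Zafeiropoulos gives counterexamples when $b\le s$.
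\item By point--line duality, the case $f(r)=r$ governs the size of \emph{Besicovitch sets}, that is, sets containing a unit segment in every direction. Refining results of R.~Davies \cite{Dav} and A.~C\'ordoba \cite{Cor}, U.~Keich \cite{Kei} showed that the exact Minkowski dimension of this class is $r^2\log(1/r)$. He placed its exact Hausdorff dimension between
\[
r^2\log(1/r)\qquad\text{and}\qquad r^2\log(1/r)\bigl(\log\log(1/r)\bigr)^{2+\eps}.
\]
\end{itemize}

We close the gaps in the last two items with one integral test, and then treat all dimensions.

\subsection{Main results}

A \emph{gauge} is an increasing homeomorphism of $[0,\infty)$. Only its behavior near $0$ matters, and explicit formulas refer to small $r$. We write $\proj_\theta$ for the projection onto the line spanned by $(\cos\theta,\sin\theta)$, where $0\le\theta<\pi$.

\begin{theorem}\label{thm:plane}
Let $f,g$ be gauges such that $f(r)/r^2$ and $g(r)/r$ are non-increasing. Consider the condition
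\begin{equation}\label{eq:test}
\int_0^1\frac{g^{-1}(\eps f(r))}{r^2}\,dr<\infty\qquad\text{for some }\eps>0.
\end{equation}
\begin{enumerate}
\item If \eqref{eq:test} holds, then $(f,g)$ is a Marstrand pair for $(2,1)$.
\item If \eqref{eq:test} fails and $f(r)/r$ is monotone, then there is a compact set $E\subset\R^2$ with $0<\cH^f(E)<\infty$ and $\cH^g(\proj_\theta E)=0$ for every $\theta\ne0$.
\end{enumerate}
\end{theorem}

Since $f(r)/r$ may be monotone in either sense, the theorem covers gauges on both sides of dimension one. For $f(r)=r^s$ with $s\le1$, and $g(r)=r^s\log^b(1/r)$, the condition is $b>s$. For sets of positive length, it reduces to
\begin{equation}\label{eq:dini}
\int_0^1\frac{dr}{g(r)}<\infty .
\end{equation}
So the gauge $r\log(1/r)$ suggested by the minimal Favard length is not the threshold, and even $r\log(1/r)\log\log(1/r)$ fails.

\begin{theorem}\label{thm:kakeya}
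Let $h(r)=rg(r)$, where $g$ is a gauge and $g(r)/r$ is non-increasing. Every planar Besicovitch set has positive $\cH^h$ measure if and only if
\[
\int_0^1\frac{r}{h(r)}\,dr<\infty .
\]
If the integral diverges, there is a compact Besicovitch set of $\cH^h$ measure zero.
\end{theorem}

In particular, all planar Besicovitch sets have positive measure for the gauge $r^2\log(1/r)(\log\log(1/r))^c$ exactly when $c>1$. Neither of Keich's two bounds is the threshold.

In higher dimensions, a second mechanism for losing measure appears. Let $0<s\le m$, and write $s=k+\sigma$ with $k$ an integer and $0<\sigma\le1$. Define
\begin{equation}\label{eq:p}
p(s,m)=\begin{cases} m/s,& k=0,\\[2pt] \min\Bigl\{\dfrac{m-k}{\sigma},\ m-k+1\Bigr\},& k\ge1.\end{cases}
\end{equation}
We call $s$ \emph{transitional} if $k\ge1$ and the two terms in the minimum agree. This happens for $m-1$ values of $s$.

\begin{theorem}\label{thm:high}
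Let $1\le m<n$, $0<s\le m$ and $p=p(s,m)$. Let $g(r)=r^s\lambda(r)$ be a gauge with $\lambda$ non-increasing.
\begin{enumerate}
\item Suppose that $\int_0^1\lambda(r)^{-q}\,\frac{dr}{r}<\infty$, where either $0<q<p$, or $q=p$ and $s$ is not transitional. Then $(r^s,g)$ is a Marstrand pair for $(n,m)$.
\item If $\int_0^1\lambda(r)^{-p}\,\frac{dr}r=\infty$, then there is a compact set $E\subset\R^n$ with $\cH^s(E)>0$ and $\cH^g(\proj_VE)=0$ for almost every $m$-plane $V$.
\end{enumerate}
\end{theorem}

This is an exact integral test unless $s$ is transitional. For transitional $s$ we do not decide the endpoint $q=p$ in (1). The following immediate consequence has no exceptions.

\begin{corollary}\label{cor:log}
Let $1\le m<n$ and $0<s\le m$. Then $\bigl(r^s,\,r^s\log^b(1/r)\bigr)$ is a Marstrand pair for $(n,m)$ if and only if $b>1/p(s,m)$.
\end{corollary}

For example, for projections onto planes the threshold is
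\[
\frac1{p(s,2)}=\begin{cases}s/2,&0<s\le1,\\ 1/2,&1\le s\le 3/2,\\ s-1,&3/2\le s\le2.\end{cases}
\]
For comparison, the standard energy argument of R.~Kaufman \cite{Kau}, run with the kernel $1/g$, requires $b>1$ when $s<m$ and $b>2$ when $s=m$.

\subsection{Ideas of proof and connections to Kakeya constructions}

A piece of $E$ of diameter $r$ carries mass about $f(r)$. To make a projection small for $\cH^g$, we would like to squeeze this piece into an interval of length $\rho(r)=g^{-1}(f(r))$. If the piece is nearly a segment, this happens for a proportion $\rho(r)/r$ of the directions. Condition \eqref{eq:test} says that these proportions are summable over dyadic $r$.

To prove Theorem \ref{thm:plane}(1), we change the kernel $1/g$ in two ways. We discard pairs of points so close together that the growth bound already controls them. We also retain only the scales at which $g(r)/r$ doubles. The second change has a precedent in the grouping of scales used in \cite{Kei}.

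For the converse we use sets which, at scale $2^{-j}$, point in a direction that moves at speed about $\rho(2^{-j})/2^{-j}$. When the test fails, this direction sweeps across every line infinitely often. Digit constructions of this type go back to the theory of Besicovitch sets; see E.~Sawyer \cite{Saw} and \cite{Kei}. Slowly turning directions also appear in \cite{JM} and in the appendix of \cite{BFVZ}. Our contribution here is to reach the optimal speed for general gauges.

When $1<s<m$, the energy method no longer suffices. We prove a weak type estimate for the densities of projected measures by removing one dimension at a time. Each step reduces to bounding the mass of the tube through two typical points. We transfer that question to $\R^{k+1}$ by an auxiliary random projection, and answer it there using the smoothing of the X-ray transform. This use of smoothing originates with Falconer \cite{Fal}; for related $L^p$ estimates see \cite{Orp,DOV}. The endpoint comes from a summation device of J.~Bourgain \cite{Bou}.

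\subsection{Structure of the paper and further results}

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:energy} we prove Theorem \ref{thm:energy}, which extends Theorem \ref{thm:plane}(1) to all dimensions. Section \ref{sec:sweep} contains the planar construction and the proof of Theorem \ref{thm:kakeya}. The two parts of Theorem \ref{thm:high} are proved in Sections \ref{sec:density} and \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The constant may depend on dimensions, exponents and gauges. Balls are closed, $\|\mu\|$ is the total mass of $\mu$, and $\proj_V\mu$ is its push-forward. The invariant probability measure on the Grassmannian $G(n,m)$ is denoted by $dV$, and random planes are distributed according to it.

If $h$ is a gauge and $h(r)/r^d$ is non-increasing, then $h(Cr)\le C^dh(r)$ for $C\ge1$. All our gauges have this doubling property, which we use without comment.

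\subsection{Standard facts}

\emph{Frostman's lemma} \cite[Chapter II]{Car} states that a Borel set $E\subset\R^n$ with $\cH^f(E)>0$ contains the compact support of a nonzero measure $\mu$ with $\mu(B(x,r))\le f(r)$ for all $x$ and $r$. Conversely, the \emph{mass distribution principle} states that $\cH^g(F)>0$ if some finite measure $\nu$ satisfies $\limsup_{r\to0}\nu(B(x,r))/g(r)<\infty$ on a subset of $F$ of positive $\nu$ measure.

We also need the transversality estimate \cite[Lemma 3.11]{Mat95}: for $v\in\R^n\setminus\{0\}$ and $t>0$,
\begin{equation}\label{eq:trans}
\int_{G(n,m)}\one\bigl[|\proj_Vv|\le t\bigr]\,dV\lesssim (t/|v|)^m .
\end{equation}

Finally, Fubini's theorem gives
\[
\int_0^1\frac{g^{-1}(\eps r)}{r^2}\,dr=\eps\int_0^\eps\frac{g^{-1}(u)}{u^2}\,du=\eps\int_0^{g^{-1}(\eps)}\Bigl(\frac1{g(v)}-\frac1\eps\Bigr)dv .
\]
So for $f(r)=r$, conditions \eqref{eq:test} and \eqref{eq:dini} are indeed equivalent.

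\section{From the integral test to positive measure}\label{sec:energy}

The case $(n,m)=(2,1)$ of the next theorem is Theorem \ref{thm:plane}(1).

\begin{theorem}\label{thm:energy}
Let $1\le m<n$, and let $f,g$ be gauges such that $f(r)/r^n$ and $g(r)/r^m$ are non-increasing. If
\[
\int_0^1\Bigl(\frac{g^{-1}(\eps f(r))}{r}\Bigr)^m\frac{dr}r<\infty
\]
for some $\eps>0$, then $(f,g)$ is a Marstrand pair for $(n,m)$.
\end{theorem}

\subsection{A lacunary energy}

Replacing $f$ by $\eps f$, we may take $\eps=1$. Let $\cH^f(E)>0$, and let $\mu$ be given by Frostman's lemma, with support $F\subset E$ of diameter at most $1$. Put
\[
\rho=g^{-1}\circ f,\qquad \varphi(r)=g(r)/r^m .
\]

If $\varphi$ is bounded near $0$, then $g(r)\sim r^m$ and the hypothesis reads $\int_0^1f(r)r^{-m-1}\,dr<\infty$. In that case $\mu$ has finite $m$-energy, so almost all its projections are absolutely continuous \cite[Theorem 9.7]{Mat95}, and we are done.

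Otherwise, choose $\delta_{j_0}>\delta_{j_0+1}>\cdots\to0$ with $\varphi(\delta_j)=2^j$, and define
\[
K_V(x,y)=\sum_{j\ge j_0}\frac{\one\bigl[\,|\proj_V(x-y)|\le\delta_j<\rho(|x-y|)\,\bigr]}{g(\delta_j)} .
\]

\begin{lemma}[Finite energy]\label{lem:finite}
We have $\iint K_V\,d\mu\,d\mu<\infty$ for almost every $V$.
\end{lemma}

\begin{proof}
The kernel vanishes on the diagonal. Let $r=|x-y|>0$. If $\delta_j<\rho(r)$, then $2^j\ge\varphi(\rho(r))$. Hence, by \eqref{eq:trans},
\[
\int K_V(x,y)\,dV\lesssim r^{-m}\sum_{j:\,\delta_j<\rho(r)}2^{-j}\lesssim\frac{1}{r^m\varphi(\rho(r))}=\frac{\rho(r)^m}{r^mf(r)} .
\]
The annulus $2^{-i-1}<|x-y|\le2^{-i}$ around $x$ has mass at most $f(2^{-i})\lesssim f(2^{-i-1})$. Therefore
\[
\iiint K_V\,d\mu\,d\mu\,dV\lesssim\|\mu\|\sum_{i\ge0}\bigl(2^i\rho(2^{-i})\bigr)^m .
\]
The sum is finite by the hypothesis, since $\rho$ is increasing.
\end{proof}

Although $K_V$ involves only the scales $\delta_j$, it controls cubes of every small size. Write $\nu=\proj_V\mu$. For a half-open cube $I\subset V$, let $e(I)$ be the integral of $K_V$ over $(\proj_V^{-1}I)^2$ with respect to $\mu\times\mu$.

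\begin{lemma}[Mass of a cube]\label{lem:cube}
If $\diam I<\delta_{j_0}$, then
\[
\nu(I)^2\lesssim g(\diam I)\bigl(e(I)+\nu(I)\bigr).
\]
\end{lemma}

\begin{proof}
Choose $j$ with $\delta_j\le\diam I<\delta_{j-1}$. Partition $I$ into $N\lesssim(\diam I/\delta_j)^m$ cubes $I'$ of diameter at most $\delta_j$. Since $\varphi(\diam I)\ge2^{j-1}$,
\[
Ng(\delta_j)\lesssim2^j(\diam I)^m\lesssim g(\diam I).
\]
The sum $\sum_{I'}\nu(I')^2$ is at most the $\mu\times\mu$ measure of the pairs $x,y\in\proj_V^{-1}I$ with $|\proj_V(x-y)|\le\delta_j$. Those with $\rho(|x-y|)>\delta_j$ contribute at most $g(\delta_j)e(I)$. The others satisfy $f(|x-y|)\le g(\delta_j)$, so they contribute at most $g(\delta_j)\nu(I)$ by the growth bound. Now apply $\nu(I)^2\le N\sum_{I'}\nu(I')^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}

Fix $V$ as in Lemma \ref{lem:finite}. For any cover of $\proj_VF$ by disjoint dyadic cubes $I$ of diameter less than $\delta_{j_0}$, Lemma \ref{lem:cube} and Cauchy--Schwarz give
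\[
\|\mu\|^2=\Bigl(\sum_I\nu(I)\Bigr)^2\lesssim\Bigl(\sum_Ig(\diam I)\Bigr)\Bigl(\iint K_V\,d\mu\,d\mu+\|\mu\|\Bigr).
\]
So $\sum_Ig(\diam I)$ is bounded away from zero over all such covers. It follows that $\cH^g(\proj_VF)>0$. \qed

\section{Sweeping sets in the plane}\label{sec:sweep}

In this section $f$ and $g$ are as in Theorem \ref{thm:plane}(2). We construct the set required there and then turn to Besicovitch sets.

\subsection{The digits and the speed}

Let $c_j=\lfloor\log_2(f(1)/f(2^{-j}))\rfloor$, so that $2^{-c_j}\sim f(2^{-j})$. If $f(r)/r$ is non-increasing, then $c_j-c_{j-1}\in\{0,1\}$ for all $j\ge1$. If it is non-decreasing, then $c_j-c_{j-1}\in\{1,2\}$ for all $j\ge1$. Define
\[
\cA=\{j\ge1:c_j-c_{j-1}\ge1\},\qquad\cB=\{j\ge1:c_j-c_{j-1}=2\},
\]
and let $a_j,b_j$ be the numbers of elements of $\cA,\cB$ in $[1,j]$. Then $a_j+b_j=c_j$, and either $\cB=\varnothing$ or $\cA=\N$.

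Since \eqref{eq:test} fails, the series $\sum_j\min\{1,2^jg^{-1}(\eps f(2^{-j}))\}$ diverges for each $\eps>0$. We can therefore choose $\eps_j\in(0,1]$, tending to zero slowly enough that
\[
\Delta_j:=\min\bigl\{1,\ 2^jg^{-1}(\eps_jf(2^{-j}))\bigr\}\qquad\text{satisfies}\qquad\sum_j\Delta_j=\infty .
\]
Put $d_j=2^{-j}\Delta_j$. By construction,
\begin{equation}\label{eq:gd}
g(d_j)\le\eps_jf(2^{-j}).
\end{equation}

Call $j$ \emph{steady} if $\Delta_i\le2^{(i-j)/2}\Delta_j$ for all $i\ge j$. Call $j$ \emph{clear} if $2^{-i}\le d_j$ for all $i\in\cB$ with $i>j$. Let $\cJ$ be the set of indices that are both steady and clear.

\begin{lemma}[Enough usable scales]\label{lem:usable}
We have $\sum_{j\in\cJ}\Delta_j=\infty$.
\end{lemma}

\begin{proof}
Given $j$, let $i\ge j$ maximize $2^{-i/2}\Delta_i$; a maximizer exists because $0<\Delta_i\le1$. Then $i$ is steady and $\Delta_j\le2^{-(i-j)/2}\Delta_i$. Summing over $j$, we see that the sum of $\Delta_i$ over steady $i$ diverges.

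It remains to show that the sum over indices that are not clear converges. We may assume that $\cB\ne\varnothing$, so that $c_j=j+b_j$. Since $g(r)\gtrsim r$ near $0$, we have
\[
\Delta_j\lesssim2^jf(2^{-j})\sim2^{-b_j}.
\]
If $j$ is not clear, then also $\Delta_j<2^{j-i}$, where $i$ is the first element of $\cB$ after $j$. This $i$ is determined by $b_j$. Grouping the indices by $b=b_j$ and $l=i-j$, we bound their total contribution by a constant times
\[
\sum_{b\ge0}\sum_{l\ge1}\min\{2^{-b},2^{-l}\}<\infty .\qedhere
\]
\end{proof}

\subsection{The construction}

We define slopes $\tau_j$, starting from $\tau_1=0$. Let $\tau_{j+1}=\tau_j$ if $j\notin\cJ$, and $\tau_{j+1}=\tau_j\pm\Delta_j$ if $j\in\cJ$. The signs are chosen so that the sequence increases until it exceeds $1$, then decreases until it is below $-2$, then increases until it exceeds $3$, and so on. Lemma \ref{lem:usable} makes this possible.

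For $j\in\cJ$, let $I_j$ be the closed interval with endpoints $\tau_j$ and $\tau_{j+1}$. Every real number lies in infinitely many of the $I_j$.

Let $E$ be the set of all points
\begin{equation}\label{eq:E}
\Bigl(\sum_{i\in\cA}\omega_i2^{-i},\ \sum_{i\in\cA}\omega_i2^{-i}\tau_i+\sum_{i\in\cB}\eta_i2^{-i}\Bigr),\qquad\omega_i,\eta_i\in\{0,1\}.
\end{equation}
It is compact, because $|\tau_i|\le i$. A \emph{cell of level $j$} is the subset obtained by prescribing the digits of index at most $j$. There are $2^{c_j}$ such cells.

Write $P_t(x,y)=y-tx$. Up to nonzero scalar factors, the maps $P_t$ with $t\in\R$ are exactly the projections $\proj_\theta$ with $\theta\ne0$.

\begin{lemma}[Cells are thin]\label{lem:thin}
If $j\in\cJ$ and $t\in I_j$, then every cell $Q$ of level $j$ satisfies $\diam P_t(Q)\le6d_j$.
\end{lemma}

\begin{proof}
For $i>j$ we have $|\tau_i-t|\le\Delta_j+\dots+\Delta_{i-1}$. Since $j$ is steady,
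\[
\sum_{i>j}2^{-i}|\tau_i-t|\le\sum_{l\ge j}2^{-l}\Delta_l\le d_j\sum_{l\ge j}2^{-(l-j)/2}\le4d_j .
\]
Since $j$ is clear, $\sum_{i\in\cB,\,i>j}2^{-i}\le2d_j$. By \eqref{eq:E}, the diameter of $P_t(Q)$ is at most the sum of these two series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}(2)]
Let $\mu$ be the law of the point \eqref{eq:E} when the digits are independent and uniform. The first coordinate lies in a given interval of length $2^{-j}$ with probability at most $3\cdot2^{-a_j}$. Conditionally on all the $\omega_i$, the second coordinate lies in a given interval of that length with probability at most $3\cdot2^{-b_j}$. Thus $\mu(B(x,r))\lesssim f(r)$ for $r\le1$, and $\cH^f(E)>0$.

If $0\in I_j$, then by Lemma \ref{lem:thin} the cells of level $j$ have diameter $\lesssim2^{-j}$. This happens for infinitely many $j$, so $\cH^f(E)<\infty$.

Finally, fix $t\in\R$. Whenever $t\in I_j$, the set $P_t(E)$ is covered by $2^{c_j}$ intervals of length $6d_j$. By \eqref{eq:gd}, $2^{c_j}g(6d_j)\lesssim\eps_j$. There are infinitely many such $j$, so $\cH^g(P_t(E))=0$.
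\end{proof}

\subsection{Proof of Theorem \ref{thm:kakeya}}

The integral in the theorem is $\int_0^1dr/g(r)$. By Section \ref{sec:prelim}, it converges exactly when \eqref{eq:test} holds with $f(r)=r$.

\emph{The convergent case.} Suppose that a Besicovitch set has $\cH^h$ measure zero. It is contained in a $G_\delta$ set $K$ with $\cH^h(K)=0$. For each nondegenerate compact interval $I$ with rational endpoints, let
\[
E_I=\{(u,v):(t,ut+v)\in K\text{ for all }t\in I\}.
\]
This is a $G_\delta$ set. Every real $u$ is the first coordinate of a point of some $E_I$, so $\cH^1(E_I)>0$ for some $I$.

For $t\in I$, the slice $K_t=\{y:(t,y)\in K\}$ contains $\{ut+v:(u,v)\in E_I\}$, which is a rescaled projection of $E_I$. By Theorem \ref{thm:plane}(1), $\cH^g(K_t)>0$ for almost every $t\in I$.

On the other hand, for each $l$ cover $K$ by sets $U_i$ with $\sum_ih(\diam U_i)<2^{-l}$. Let $J_i$ be an interval of length $\diam U_i$ containing the first coordinates of the points of $U_i$, and put
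\[
G_l=\sum_ig(\diam U_i)\one_{J_i}.
\]
Then $\int G_l<2^{-l}$, so $G_l(t)\to0$ for almost every $t$. For such $t$ we have $\cH^g(K_t)=0$, a contradiction.

\emph{The divergent case.} Perform the construction with $f(r)=r$, so that $\cA=\N$ and $\cB=\varnothing$. Let
\[
K=\{(t,P_t(z)):z\in E,\ 0\le t\le1\}.
\]
The first coordinates of the points of $E$ fill $[0,1]$. So the compact set $K$ contains a unit segment of every slope in $[-1,0]$, and four rotated copies of it form a Besicovitch set. We show that $\cH^h(K)=0$.

Take a monotone run of $(\tau_j)$ that crosses $[0,1]$ and begins after an index $j_1$. The intervals $I_j$ of this run that meet $[0,1]$ cover it, and their lengths $\Delta_j$ add up to at most $3$.

Fix one of them. By Lemma \ref{lem:thin}, the part of $K$ above $I_j$ lies within vertical distance $6d_j$ of $2^j$ lines with slopes in $[-1,0]$, one for each cell. Splitting $I_j$ into $2^j$ intervals of length $d_j$, we cover this part by $4^j$ sets of diameter $O(d_j)$. By \eqref{eq:gd}, their cost is at most a constant times
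\[
4^jh(d_j)=4^jd_j\,g(d_j)\le\eps_j\Delta_j .
\]
The cost of the whole cover is thus $O(\sup_{j\ge j_1}\eps_j)$, which tends to zero as $j_1\to\infty$. \qed

\section{Densities of projections in higher dimensions}\label{sec:density}

Until Section \ref{sec:proofhigh}, we assume that $1<s<m<n$. Thus $s=k+\sigma$ with $k\ge1$, and $p=p(s,m)>1$. Our aim is the following estimate.

\begin{proposition}\label{prop:weak}
Let $\mu$ be a finite measure on $\R^n$ with $\mu(B(x,r))\le r^s$ for all $x$ and $r$. Let $0<q<p$, or let $q=p$ with $s$ not transitional. Then, for all $\delta>0$ and $L\ge1$,
\[
\int_{G(n,m)}\mu\bigl\{x:\proj_V\mu\bigl(B(\proj_Vx,\delta)\bigr)>L\delta^s\bigr\}\,dV\lesssim L^{-q}\|\mu\| .
\]
\end{proposition}

Projection destroys the pointwise growth bound, so we work with an averaged version of it. For a finite measure $\mu$ on a Euclidean space, put
\[
S_q(\mu,r)=\int\Bigl(\frac{\mu(B(x,r))}{r^s}\Bigr)^qd\mu(x).
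\]
If $\mu^\delta$ is $\delta^{-s}$ times the image of $\mu$ under $x\mapsto x/\delta$, then
\begin{equation}\label{eq:scale}
S_q(\mu^\delta,r)=\delta^{-s}S_q(\mu,\delta r),\qquad\|\mu^\delta\|=\delta^{-s}\|\mu\| .
\end{equation}
We will therefore work at scale $1$. The exponents are governed by the strictly increasing function
\[
\Gamma(q)=\max\{k+\sigma q,\ k-1+q\}.
\]
By \eqref{eq:p}, $p$ is the solution of $\Gamma(p)=m$. Moreover, $s$ is transitional exactly when $(1-\sigma)p=1$. Call $q$ \emph{regular} if $q>1$ and $(1-\sigma)q\ne1$.

\subsection{The tube through two points}

For $R\in\{2,4,8,\dots\}$ and $x\ne y$, let $T_{xy}$ be the set of points of $B(x,R)$ within distance $3$ of the line through $x$ and $y$. Define
\[
\Lambda_R(\mu)=\iint_{R/2<|x-y|\le R}\mu(T_{xy})^{q-1}\,d\mu(x)\,d\mu(y).
\]

\begin{lemma}[Thin tubes]\label{lem:tubes}
Let $d\ge k+2$ and let $q$ be regular. For each $R$ there is a probability vector $(w_r)$, indexed by $r\in\{1,2,4,\dots\}$, such that every finite measure $\mu$ on $\R^d$ satisfies
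\[
\Lambda_R(\mu)\lesssim R^{\Gamma(q)}\sum_rw_rS_q(\mu,r).
\]
The implicit constant does not depend on $R$ or $\mu$.
\end{lemma}

\begin{proof}
Partition $\R^d$ into cubes $Q$ of side $R$. Then
\[
\Lambda_R(\mu)\le\sum_Q\Lambda_R(\mu|_{3Q}),\qquad\sum_QS_q(\mu|_{3Q},r)\lesssim S_q(\mu,r).
\]
So we may assume that the support of $\mu$ has diameter at most $R'$, where $R'\ge R$ is a power of two with $R'\sim R$.

Below, $r$ ranges over the powers of two in $[1,R]$. Put $\kappa=1-(1-\sigma)q$, which is nonzero. Let $r_0=R$ if $\kappa>0$ and $r_0=1$ if $\kappa<0$. Set
\[
D_r=1+|\log_2(r/r_0)|,\qquad\alpha_r=\tfrac12D_r^{-2},
\]
so that $\sum_r\alpha_r\le1$.

\emph{Step 1: an auxiliary projection.} Let $U$ be a random $(k+1)$-plane in $\R^d$. By \eqref{eq:trans}, there is $c>0$ such that $|\proj_Uv|\ge2c|v|$ with probability at least $9/10$, for every $v$. Let $C\ge1$ be a constant depending only on $c$, to be specified in Step 2. Define
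\[
M_r(z)=\E_U\bigl[\proj_U\mu\bigl(B(\proj_Uz,8Cr)\bigr)\bigr].
\]
Call $z$ \emph{good} for $U$ if
\[
\proj_U\mu\bigl(B(\proj_Uz,8Cr)\bigr)\le100M_r(z)/\alpha_r\qquad\text{for every }r .
\]
By Markov's inequality, each $z$ is good with probability at least $99/100$. Let $\nu=\nu_U$ be the projection to $U$ of the restriction of $\mu$ to the good points.

For $z$ in the support of $\mu$, \eqref{eq:trans} gives
\[
M_r(z)\lesssim\sum_{r\le r'\le R'}(r/r')^{k+1}\mu(B(z,r')),
\]
where $r'$ ranges over powers of two. By Minkowski's inequality,
\[
\|M_r\|_{L^q(\mu)}\lesssim r^s\sum_{r\le r'\le R'}(r/r')^{1-\sigma}S_q(\mu,r')^{1/q}.
\]
The coefficients $(r/r')^{1-\sigma}$ add up to $O(D_r)$. Indeed, their sum is $O(1)$ if $\sigma<1$, while if $\sigma=1$ then $r_0=R$ and there are $O(D_r)$ terms.

By Jensen's inequality, there is thus a weighted average $\overline S_r$ of the numbers $S_q(\mu,r')$, with weights independent of $\mu$, such that for every $U$,
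\begin{equation}\label{eq:nu}
\int\nu(B(u,8Cr))^q\,d\nu(u)\lesssim\alpha_r^{-q}\|M_r\|_{L^q(\mu)}^q\lesssim r^{sq}D_r^{3q}\,\overline S_r .
\end{equation}

Now fix $x,y$ with $R/2<|x-y|\le R$. With probability at least $1/2$, all of the following hold: $x$ and $y$ are good; $|\proj_U(x-y)|\ge cR$; and the good points carry at least half of $\mu(T_{xy})$. (By Markov's inequality, the last condition fails with probability at most $1/50$.)

Also, $\proj_U$ maps $T_{xy}$ into the tube $T_{uv}\subset U$ determined by $u=\proj_Ux$ and $v=\proj_Uy$. Hence
\begin{equation}\label{eq:reduce}
\Lambda_R(\mu)\lesssim\E_U\iint_{cR\le|u-v|\le R}\nu(T_{uv})^{q-1}\,d\nu(u)\,d\nu(v).
\end{equation}

\emph{Step 2: passing to the X-ray transform.} Fix $U$ and identify it with $\R^{k+1}$. Parametrize lines $\ell$ by a direction $e\in S^k$ and a point of $e^\perp$, with the usual measure $d\ell$. Let $Xh(\ell)=\int_\ell h$, and let $\ell(t)$ be the $t$-neighborhood of $\ell$.

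If $cR\le|u-v|\le R$, the lines with $u,v\in\ell(1)$ have measure $\gtrsim R^{-k}$. Each of them satisfies $T_{uv}\subset\ell(C)$, provided $C$ is large enough in terms of $c$; this fixes $C$. By Fubini's theorem, the double integral in \eqref{eq:reduce} is at most a constant times
\[
R^k\int\nu(\ell(C))^{q+1}\,d\ell .
\]

Let $\Psi_r$ be the uniform probability density on $B(0,2Cr)$, and put
\[
h_r=\nu*\Psi_1*\Psi_2*\Psi_4*\dots*\Psi_r .
\]
Then $\nu(\ell(C))\lesssim Xh_1(\ell)$, and so
\begin{equation}\label{eq:X}
\Lambda_R(\mu)\lesssim R^k\,\E_U\|Xh_1\|_{q+1}^{q+1}.
\end{equation}
Moreover, $h_r(w)\lesssim r^{-(k+1)}\nu(B(w,4Cr))$. By Fubini's theorem and \eqref{eq:nu},
\begin{equation}\label{eq:hr}
\|h_r\|_{q+1}^{q+1}\lesssim r^{-(k+1)q}\int\nu(B(u,8Cr))^q\,d\nu(u)\lesssim r^{-(1-\sigma)q}D_r^{3q}\,\overline S_r .
\end{equation}

\emph{Step 3: summing the scales.} All the $h_r$ are supported in one ball of radius $O(R)$. On functions supported in that ball, consider the operator $h\mapsto X(h-h*\Psi_{2r})$. Its norm on $L^\infty$ is $O(R)$. Its norm on $L^2$ is $O(r^{1/2})$, because Plancherel's theorem gives
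\[
\|Xh\|_2^2\sim\int|\widehat h(\xi)|^2\frac{d\xi}{|\xi|},
\qquad\text{while}\qquad|1-\widehat\Psi_{2r}(\xi)|^2\lesssim r|\xi| .
\]
By the Riesz--Thorin theorem, for $r<R$,
\[
\|X(h_r-h_{2r})\|_{q+1}^{q+1}\lesssim rR^{q-1}\|h_r\|_{q+1}^{q+1}.
\]
H\"older's inequality along each line gives the matching bound $\|Xh_R\|_{q+1}^{q+1}\lesssim R^q\|h_R\|_{q+1}^{q+1}$.

Write $h_1=h_R+\sum_{r<R}(h_r-h_{2r})$. Combining these bounds with \eqref{eq:X} and \eqref{eq:hr}, and using $r^\kappa\sim r_0^\kappa2^{-|\kappa|D_r}$, we obtain
\[
\Lambda_R(\mu)\lesssim R^{k+q-1}r_0^\kappa\Bigl(\sum_r\bigl(2^{-|\kappa|D_r}D_r^{3q}\bigr)^{\frac1{q+1}}\,\overline S_r^{\frac1{q+1}}\Bigr)^{q+1}.
\]
The coefficients inside the sum add up to $O(1)$. By Jensen's inequality, the last factor is bounded by a constant times a weighted average of the $\overline S_r$, with weights independent of $\mu$. Finally, $R^{k+q-1}r_0^\kappa=R^{\Gamma(q)}$.
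\end{proof}

\subsection{Removing one dimension at a time}

Let $\nu$ be a random finite measure on $\R^{l+1}$, where $l\ge k+1$, and let $V$ be an independent random hyperplane. Put $Y_1(x)=\nu(B(x,1))$, and for $R=2,4,8,\dots$ put
\[
Y_R(x)=\nu\{y:R/2<|x-y|\le R,\ |\proj_V(x-y)|\le1\}.
\]
Then
\begin{equation}\label{eq:sumY}
\proj_V\nu\bigl(B(\proj_Vx,1)\bigr)=\sum_RY_R(x).
\end{equation}

\begin{lemma}[One step]\label{lem:step}
Let $q$ be regular, and suppose that $\E S_q(\nu,r)\le A$ for all $r\ge1$. Then, for $R=1,2,4,\dots$,
\[
\E\int Y_R^q\,d\nu\lesssim R^{\Gamma(q)-l}A .
\]
In particular, if $\Gamma(q)<l$, then $\E S_q(\proj_V\nu,1)\lesssim A$.
\end{lemma}

\begin{proof}
The case $R=1$ is the hypothesis. Let $R\ge2$, and suppose that $y$ belongs to the set defining $Y_R(x)$. The sine of the angle between $y-x$ and $V^\perp$ is then at most $2/R$. So the whole of that set lies in $T_{xy}$, and
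\[
Y_R(x)^q\le\int_{R/2<|x-y|\le R}\one\bigl[|\proj_V(x-y)|\le1\bigr]\,\nu(T_{xy})^{q-1}\,d\nu(y).
\]
Integrating in $x$ and $V$ and using \eqref{eq:trans}, we get $\E\int Y_R^q\,d\nu\lesssim R^{-l}\,\E\Lambda_R(\nu)$. Now apply Lemma \ref{lem:tubes}. The last claim follows from \eqref{eq:sumY} and Minkowski's inequality.
\end{proof}

\begin{lemma}[Moments]\label{lem:moments}
Let $\mu$ be as in Proposition \ref{prop:weak}, let $q$ be regular, and let $l$ be an integer with $\Gamma(q)<l\le n$. Then, for all $r>0$,
\[
\int_{G(n,l)}S_q(\proj_V\mu,r)\,dV\lesssim\|\mu\| .
\]
\end{lemma}

\begin{proof}
For $l=n$ this is immediate from the growth bound. We proceed by downward induction on $l$, noting that $l>\Gamma(q)>s$ implies $l\ge k+1$.

A random hyperplane $V$ of a random $(l+1)$-plane $U$ is a random $l$-plane, and $\proj_V=\proj_V\circ\proj_U$. So Lemma \ref{lem:step}, applied to $\nu=\proj_U\mu$, gives the claim for $r=1$. For general $r$, apply this to $\mu^r$, which satisfies the same growth bound, and use \eqref{eq:scale}.
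\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
By \eqref{eq:scale} we may take $\delta=1$. If $q<p$, choose a regular exponent in $(q,p)$ and apply Lemma \ref{lem:moments} with $l=m$, followed by Chebyshev's inequality.

Suppose now that $q=p$ and $s$ is not transitional. Near $p$ the function $\Gamma$ is linear, say $\Gamma(q')=m+\beta(q'-p)$ with $\beta\in\{\sigma,1\}$. Choose regular exponents $q_-<p<q_+$ in this range, with $\Gamma(q_+)<m+1$.

Let $\nu=\proj_U\mu$ for a random $(m+1)$-plane $U$, and let $V$ be a random hyperplane of $U$. By Lemma \ref{lem:moments} with $l=m+1$, and Lemma \ref{lem:step} with $l=m$,
\[
\Bigl(\E\int Y_R^{q_\pm}\,d\nu\Bigr)^{1/q_\pm}\lesssim R^{\beta(1-p/q_\pm)}\|\mu\|^{1/q_\pm}.
\]
The power of $R$ is positive for $q_+$ and negative for $q_-$.

Split the sum \eqref{eq:sumY} into the part $Z_+$ with $R\le L^{1/\beta}$ and the remaining part $Z_-$. Summing the two geometric series gives
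\[
\E\int Z_\pm^{q_\pm}\,d\nu\lesssim L^{q_\pm-p}\|\mu\| .
\]
By Chebyshev's inequality, $\E\,\nu\{Z_\pm>L/2\}\lesssim L^{-p}\|\mu\|$, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:high}(1)}\label{sec:proofhigh}

After multiplying $g$ by a constant, we may assume that $\lambda\ge1$ on $(0,1]$.

Suppose first that $s\le1$ or $s=m$, so that $p=m/s$. For $r\le1$, the number $\rho=g^{-1}(r^s)$ is at most $r$, and therefore
\[
(\rho/r)^m=\lambda(\rho)^{-m/s}\le\lambda(r)^{-p}\le\lambda(r)^{-q}.
\]
So Theorem \ref{thm:energy} applies.

Now let $1<s<m$. Given $E$ with $\cH^s(E)>0$, take $\mu$ from Frostman's lemma. Apply Proposition \ref{prop:weak} with $\delta=2^{-j}$ and $L=\lambda(2^{-j})$. The bounds $\lambda(2^{-j})^{-q}$ are summable in $j$. By the Borel--Cantelli lemma, for almost every $V$ and $\mu$-almost every $x$,
\[
\proj_V\mu\bigl(B(\proj_Vx,2^{-j})\bigr)\le g(2^{-j})\qquad\text{for all large }j .
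\]
The mass distribution principle gives $\cH^g(\proj_VE)>0$. \qed

\section{Sweeping sets in higher dimensions}\label{sec:examples}

We prove Theorem \ref{thm:high}(2), again assuming that $\lambda\ge1$ on $(0,1]$. The direction now has to sweep out a space of dimension $N$, and we drive it along a space-filling curve.

\subsection{The two types of examples}

Each term of \eqref{eq:p} corresponds to a choice of parameters.
\begin{itemize}
\item If $p=(m-k)/\sigma$, which includes the case $k=0$, take $a=\sigma$, $N=m-k$ and $C=\{0\}\subset\R^N$.
\item Otherwise $k\ge1$ and $p=m-k+1$. Take $a=1$ and $N=m-k+1$, and let $C\subset\R^N$ be a compact Ahlfors $\sigma$-regular set.
\end{itemize}
In both cases $p=N/a$, and the set $W=C\times[0,1]^{m-N}\subset\R^m$ is Ahlfors $(s-a)$-regular.

The series $\sum_j\lambda(4^{-j})^{-p}$ diverges. So we can choose a non-increasing sequence $\eps_j\in(0,1]$ tending to zero such that
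\[
\Delta_j:=\eps_j\lambda(4^{-j})^{-1/a}\qquad\text{satisfies}\qquad\sum_j\Delta_j^N=\infty .
\]
The sequence $\Delta_j$ is non-increasing and at most $1$. Let $u_1=0$. Put $u_{j+1}=u_j+\Delta_j^N$ if $\Delta_j\ge2^{-j}$, and $u_{j+1}=u_j$ otherwise. The omitted terms have a finite sum, so $u_j\to\infty$.

Let $\gamma:[0,\infty)\to\R^N$ be a curve that visits every point at arbitrarily large times and satisfies
\[
|\gamma(u)-\gamma(u')|\lesssim|u-u'|^{1/N}+|u-u'| .
\]
Such a curve is obtained by concatenating pieces of unit duration, each of which is either a Hilbert curve filling a unit cube or a segment of length at most one. Put $\tau_j=\gamma(u_j)$, so that $|\tau_j|\lesssim j$.

Choose $\cA\subset\N$ with exactly $\lfloor aj\rfloor$ elements in $[1,j]$ for every $j$. We work in $\R^{m+1}=\R\times\R^N\times\R^{m-N}$, viewed as a subspace of $\R^n$, and define the compact set
\[
E=\Bigl\{\sum_{i\in\cA}\omega_i2^{-i}(1,\tau_i,0)+(0,w)\ :\ \omega_i\in\{0,1\},\ w\in W\Bigr\}.
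\]

\subsection{Proof of Theorem \ref{thm:high}(2)}

Choose the digits independently and uniformly, and choose $w$ independently according to the regular measure on $W$. The first coordinate lies in a given interval of length $r\le1$ with probability $O(r^a)$. Conditionally on the digits, the other coordinates lie in a given ball of radius $r$ with probability $O(r^{s-a})$. Hence $\cH^s(E)>0$.

For almost every $V\in G(n,m)$, the map $\proj_V$ is injective on $\{0\}\times\R^m$. Its kernel in $\R^{m+1}$ is then spanned by a vector $(1,t,v)$. So on $\R^{m+1}$ it equals a linear map composed with
\[
P(x,y,z)=(y-tx,\ z-vx).
\]
It is enough to show that $\cH^g(P(E))=0$ for all $t$ and $v$. The constants below may depend on $v$. We have
\[
P(E)\subset(Z+C)\times[-1-|v|,1+|v|]^{m-N},
\]
where
\[
Z=\Bigl\{\sum_{i\in\cA}\omega_i2^{-i}(\tau_i-t):\omega_i\in\{0,1\}\Bigr\}.
\]

There are infinitely many $j$ with $u_j<u_{j+1}$ and $t\in\gamma([u_j,u_{j+1}])$. Fix one, and put $d=2^{-j}\Delta_j$. Note that $d\ge4^{-j}$. For $i>j$ we have $u_i-u_j\le(i-j)\Delta_j^N$, and so $|\tau_i-t|\lesssim(i-j)\Delta_j$. It follows that
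\[
\sum_{i>j}2^{-i}|\tau_i-t|\lesssim d .
\]
Thus $Z$ is covered by at most $2^{aj}$ balls of radius $O(d)$. Consequently $P(E)$ is covered by $O(2^{aj}d^{-(s-a)})$ sets of diameter $O(d)$. The cost of this cover is at most a constant times
\[
2^{aj}d^{-(s-a)}g(d)=\Delta_j^a\,\lambda(d)\le\Delta_j^a\,\lambda(4^{-j})=\eps_j^a .
\]
Letting $j\to\infty$ along these indices gives $\cH^g(P(E))=0$. \qed

\end{document}
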